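\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\eps{\varepsilon}
\newcommand{\de}[1]{\mathrm{d}#1}
\DeclareMathOperator{\tr}{tr}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Optimal H\"older regularity for parabolic equations]{Optimal H\"older regularity for parabolic equations with measurable two-phase coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal exponent in the Krylov--Safonov theorem, in every dimension, for the equations
\[
\partial_t u=\tr\left(A(x,t)D^2u\right)
\]
whose measurable coefficients take values in the segment joining two positive definite matrices. For $\partial_tu=a(x,t)\Delta u$ the exponent is the root of an explicit equation. As consequences we obtain the optimal exponent in Nash's theorem in one space dimension, and the optimal regularity of the time derivative in Barenblatt's equation.
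\end{abstract}

\maketitle

\section{Introduction}

Let $A_0\neq A_1$ be symmetric, positive definite $N\times N$ matrices, $N\geq1$, and let $L_i=\tr(A_iD^2)$. The subject of this paper is the equation
\begin{equation}\label{eq:main}
\partial_tu=L_\theta u:=(1-\theta)L_0u+\theta L_1u,
\end{equation}
where $\theta=\theta(x,t)\in[0,1]$ is only assumed to be measurable. The model case is that of a scalar diffusivity,
\begin{equation}\label{eq:scalar}
\partial_tu=a(x,t)\Delta u,\qquad 1\leq a\leq\Lambda .
\end{equation}
By the theorem of Krylov and Safonov \cite{ks}, solutions are H\"older continuous with an exponent independent of $\theta$. Our purpose is to determine the best such exponent.

The classical proofs of H\"older continuity, going back to Nash \cite{nash} in divergence form and to Kruzhkov \cite{kru} for the gradient in one space variable, produce exponents which are not sharp. Exact values are known mainly for elliptic equations in the plane. We mention the theorem of Piccinini and Spagnolo \cite{ps} and, for the integrability of the gradient in mixtures of two materials, the paper \cite{npp}. In nondivergence form, explicit planar estimates can be found in \cite{bk}, while Safonov \cite{saf} showed that in three dimensions the exponent can be arbitrarily small. Equation \eqref{eq:scalar} is also a basic tool for reaction-diffusion and cross-diffusion systems, through both its $L^2$ theory \cite{pis} and its H\"older estimates \cite{fmt,bdd}; in \cite{bdd} the latter are proved directly for solutions which increase in time. In the opposite direction, Caffarelli and Stefanelli \cite{cs} used radial two-phase self-similar solutions to disprove $C^{2,1}$ regularity for fully nonlinear parabolic equations. To our knowledge, the optimal exponent for \eqref{eq:scalar} was not known in any dimension.

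We write $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0)$ and $Q_r=Q_r(0,0)$. By a solution in a cylinder $Q$ we mean a function in
\[
W(Q):=\left\{u:\ u,\ \nabla u,\ D^2u,\ \partial_tu\in L^2(Q)\right\}
\]
which satisfies the equation almost everywhere. For $0<\gamma<2$, the space $\C^\gamma(Q)$ consists of the continuous functions for which
\[
\sup|u|+\sup\frac{|u(x+h,t)-2u(x,t)+u(x-h,t)|}{|h|^\gamma}
+\sup\frac{|u(x,t)-u(x,t')|}{|t-t'|^{\gamma/2}}
\]
is finite, and this quantity is its norm. This is the usual parabolic H\"older scale: in the space variables it gives $C^{0,\gamma}$ if $\gamma<1$, the Zygmund class if $\gamma=1$, and $C^{1,\gamma-1}$ if $\gamma>1$.

The answer involves the decay rate of a Bellman equation. By a theorem of Armstrong and Trokhimtchouk \cite[Theorem 1.1]{at}, there is a unique $\sigma>0$ for which
\begin{equation}\label{eq:bellman}
\partial_s\Psi=\max\{L_0\Psi,L_1\Psi\}\qquad\text{in }\R^N\times(0,\infty)
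\end{equation}
has a viscosity solution of the form
\begin{equation}\label{eq:selfsim}
\Psi(x,s)=s^{-\sigma/2}P(x/\sqrt s),\qquad 0<P(y)\leq Ce^{-c|y|^2},
\end{equation}
and $P$ is unique up to a positive factor. For $L_0=\Delta$, $L_1=\Lambda\Delta$ this is the anomalous solution of Barenblatt's equation, studied by Kamin, Peletier and V\'azquez \cite{kpv}. Our main result reads as follows.

\begin{theorem}[Optimal H\"older bounds]\label{thm:main}
The number
\[
\alpha:=\sigma+2-N
\]
belongs to $(0,2)$. For every measurable $\theta\colon Q_1\to[0,1]$, every solution of \eqref{eq:main} in $Q_1$ satisfies
\[
\|u\|_{\C^\alpha(Q_{1/2})}\leq C\|u\|_{L^2(Q_1)},
\]
with $C=C(A_0,A_1)$. There are a coefficient $\theta$, with values in $\{0,1\}$, and a corresponding solution in $Q_1$ which belongs to $\C^\gamma(Q_{1/2})$ for no $\gamma>\alpha$.
\end{theorem}

For a scalar diffusivity the exponent is determined by a balance between two eigenvalues. Given an open set $\omega\subset\R^d$, let
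\begin{equation}\label{eq:gamma}
\mu(\omega):=\inf\left\{\frac{2\int|\nabla\phi|^2e^{-|y|^2/4}\,\de y}{\int\phi^2e^{-|y|^2/4}\,\de y}:\ \phi\in C_c^\infty(\omega)\setminus\{0\}\right\}.
\end{equation}
For every $\Lambda>1$ there is exactly one radius $R$ such that
\begin{equation}\label{eq:balance}
\mu(B_R)=\mu\big(\R^d\setminus\overline{B}_{R/\sqrt\Lambda}\big)=:\alpha_d(\Lambda).
\end{equation}
In terms of Kummer's functions $M$ and $U$, this says that the first positive zero of $M(-\alpha_d/2,d/2,\cdot)$ is $\Lambda$ times the last positive zero of $U(-\alpha_d/2,d/2,\cdot)$.

\begin{theorem}[The value of the exponent]\label{thm:value}
The optimal exponent for \eqref{eq:scalar} is $\alpha_N(\Lambda)$. More generally, if $1\leq d\leq N$ and $x=(x',x'')\in\R^d\times\R^{N-d}$, the optimal exponent for
\[
\partial_tu=a(x,t)\Delta_{x'}u+\Delta_{x''}u,\qquad1\leq a\leq\Lambda,
\]
is $\alpha_d(\Lambda)$. The function $\alpha_d$ is continuous and strictly decreasing, $\alpha_d(1^+)=2$, and as $\Lambda\to\infty$
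\begin{gather*}
\alpha_1(\Lambda)-1\sim2\sqrt{\frac{z_*}{\pi\Lambda}},\qquad
\alpha_2(\Lambda)\sim\frac2{\log\Lambda},\\
\alpha_d(\Lambda)\sim\frac{2}{\Gamma(d/2-1)}\left(\frac{(d-2)\log\Lambda}{2\Lambda}\right)^{(d-2)/2}\qquad(d\geq3),
\end{gather*}
where $z_*\approx0.854$ is the positive zero of $M(-1/2,1/2,\cdot)$.
\end{theorem}

Thus for $N\geq2$ there is a critical ratio $\Lambda_N$, defined by $\alpha_N(\Lambda_N)=1$. Below it the solutions of \eqref{eq:scalar} have H\"older continuous gradient, and above it they need not be Lipschitz in space. On the other hand, if $A_1-A_0$ has rank one, a linear change of variables leads to the case $d=1$. The gradient is then H\"older continuous, whatever the dimension and the contrast.

When $N=1$, equation \eqref{eq:scalar} is the general uniformly parabolic equation in nondivergence form, and its derivative is the general one in divergence form. This yields a parabolic counterpart of \cite{ps}.

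\begin{corollary}[Nash's theorem on the line]\label{cor:nash}
Let $N=1$ and let $v$, with $v,\partial_xv\in L^2(Q_1)$, be a weak solution of
\[
\partial_tv=\partial_x\big(a(x,t)\partial_xv\big),\qquad1\leq a\leq\Lambda .
\]
Then $\|v\|_{\C^{\alpha_1(\Lambda)-1}(Q_{1/2})}\leq C(\Lambda)\|v\|_{L^2(Q_1)}$, and the exponent cannot be increased.
\end{corollary}

The worst solution of the linear equation \eqref{eq:scalar} also solves a nonlinear one. For this reason the same number gives a sharp estimate of Evans--Krylov type.

\begin{corollary}[Barenblatt's equation]\label{cor:barenblatt}
Let $F\colon\R\to\R$ be Lipschitz, with $1\leq F'\leq\Lambda$ a.e., and let $w\in W(Q_1)$ solve $\partial_tw=F(\Delta w)$. Then $\partial_tw\in\C^{\alpha_N(\Lambda)}(Q_{1/2})$, and the same holds for $D^2w$ if $\alpha_N(\Lambda)<1$. Both statements are optimal for $F(p)=\max\{p,\Lambda p\}$.
\end{corollary}

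The proofs rest on the operator
\[
T:=L_1-L_0 .
\]
Although the coefficients of \eqref{eq:main} cannot be differentiated, $Tu$ solves the adjoint of the very same equation, and $|Tu|$ is an adjoint subsolution. Since $\Psi$ is a supersolution for all $\theta$ at once, pairing it with $|Tu|$ gives a monotonicity formula. That anomalous exponents govern the concentration of nonnegative adjoint solutions is known in the language of controlled martingales \cite{gpz,az}; here this principle is applied to the second derivatives of an arbitrary solution. For one particular $\theta$ the signed pairing is constant in time, and this proves optimality.

Two limits of the result should be noted. The argument needs the coefficients to vary in a segment, so for $N\geq2$ it does not give the best exponent for the class of all uniformly elliptic matrices. Moreover, when $\alpha=1$ our estimate is in the Zygmund class, and we do not decide whether solutions are Lipschitz in space in that case.

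\section{Monotonicity formulae}\label{sec:mono}

In this section we prove the monotonicity formula and the corresponding conservation law. Constants depend only on $A_0$ and $A_1$, unless otherwise stated, and we write $A=(a_{ij})=(1-\theta)A_0+\theta A_1$.

We first collect some properties of $\Psi$, normalized by $P(0)=1$. By uniqueness, $P$ is even. Equation \eqref{eq:bellman} is convex, so the interior Evans--Krylov estimates \cite{wang} show that $\partial_s\Psi$ and $D^2\Psi$ are continuous. Applied in $B_1(y)\times(1/2,1]$, they also show that $\nabla P$ and $D^2P$ have Gaussian decay. In particular
\begin{equation}\label{eq:psibound}
\Psi(x,s)\leq C(|x|^2+s)^{-\sigma/2},\qquad|\nabla\Psi(x,s)|\leq C(|x|^2+s)^{-(\sigma+1)/2}.
\end{equation}

\begin{remark}\label{rem:less2}
We have $\int TP=0$. Also $TP\not\equiv0$, because its Fourier transform is the product of a nonzero quadratic form and of $\hat P$, and $\hat P(0)>0$. Writing \eqref{eq:bellman} as $\partial_s\Psi=L_0\Psi+(T\Psi)^+$ and integrating in $x$ at $s=1$, we find
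\[
\frac{N-\sigma}2\int_{\R^N}P=\int_{\R^N}(TP)^+>0 .
\]
Hence $\sigma<N$, that is $\alpha<2$.
\end{remark}

\subsection{A monotonicity formula for second derivatives}

\begin{proposition}\label{prp:mono}
Let $u$ solve \eqref{eq:main} in $\Omega\times I$, where $\Omega\subset\R^N$ is open and $I$ is a bounded open interval. Let $x_0\in\R^N$, $\tau\geq\sup I$ and $\psi(x,t)=\Psi(x-x_0,\tau-t)$. If $\eta(x,t)\geq0$ is smooth and vanishes for $x$ outside a compact subset of $\Omega$, then
\begin{equation}\label{eq:mono}
\frac{\de{}}{\de t}\int_\Omega|Tu|\,\eta\psi\,\de x\leq\int_\Omega|Tu|\big[\psi(\partial_t\eta+L_\theta\eta)+2A\nabla\eta\cdot\nabla\psi\big]\de x
\end{equation}
in the sense of distributions on $I$. In particular, if $\Omega=\R^N$ and $I=(-1,0)$, then
\[
\Phi(r):=\frac1{r^{N-2+\alpha}}\int_{\R^N}|Tu(x,-r^2)|\,P(x/r)\,\de x
\]
agrees a.e. in $(0,1)$ with a nondecreasing function.
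\end{proposition}

To prove the proposition we approximate $u$ by solutions of equations with smooth coefficients. This is possible thanks to the following $L^2$ estimate, obtained by the perturbation argument of Cordes \cite{cordes}.

\begin{lemma}\label{lem:L2}
Let $I=(t_1,t_2)$ be bounded and let $\theta\colon\R^N\times I\to[0,1]$ be measurable. For every $f\in L^2(\R^N\times I)$ there is a unique $v\in W(\R^N\times I)$ such that
\[
\partial_tv-L_\theta v=f,\qquad v(\cdot,t_1)=0,
\]
and $\|v\|_W\leq C(A_0,A_1,|I|)\|f\|_{L^2}$. Furthermore, every solution of \eqref{eq:main} in $Q_1$ satisfies
\begin{equation}\label{eq:cacc}
\|D^2u\|_{L^2(Q_{7/8})}\leq C\|u\|_{L^2(Q_1)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the solution operator for $\theta\equiv1/2$. It is an isomorphism from $L^2$ onto $\{v\in W:v(\cdot,t_1)=0\}$, given by
\[
\widehat{Sg}(\xi,t)=\int_{t_1}^te^{-(t-t')q(\xi)}\hat g(\xi,t')\,\de t',\qquad q(\xi)=\tfrac12(A_0+A_1)\xi\cdot\xi .
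\]
Young's inequality in time and Plancherel's theorem give
\[
\|TSg\|_{L^2}\leq2\kappa\|g\|_{L^2},\qquad\kappa:=\max_{|\xi|=1}\frac{|(A_1-A_0)\xi\cdot\xi|}{(A_1+A_0)\xi\cdot\xi}<1 .
\]
The function $v=Sg$ solves our problem if and only if $g=f+(\theta-\frac12)TSg$. As $|\theta-\frac12|\leq\frac12$, the first assertion follows from the contraction principle.

Now let $7/8\leq r<r'\leq1$, and apply the estimate to the product of $u$ with a cutoff which equals $1$ in $Q_r$ and vanishes near the parabolic boundary of $Q_{r'}$. After interpolating $\nabla u$ between $u$ and $D^2u$ we obtain
\[
\|D^2u\|_{L^2(Q_r)}\leq\tfrac12\|D^2u\|_{L^2(Q_{r'})}+C(r'-r)^{-2}\|u\|_{L^2(Q_1)},
\]
and the usual iteration on the radii yields \eqref{eq:cacc}.
\end{proof}

\begin{lemma}\label{lem:kato}
Let $u$ solve \eqref{eq:main} in $Q=\Omega\times I$. Then $u$ is the limit in $W(Q)$ of smooth solutions $u_n$, corresponding to smooth coefficients $0\leq\theta_n\leq1$ with $\theta_n\to\theta$ a.e. Moreover
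\begin{equation}\label{eq:kato}
\int_Q|Tu|\,(\partial_t\varphi+L_\theta\varphi)\,\de x\,\de t\geq0
\end{equation}
for every $\varphi\geq0$ which is compactly supported in $Q$, of class $C^2$ in $x$ and $C^1$ in $t$.
\end{lemma}

\begin{proof}
Extend $\theta$ by zero and let $\theta_n$ be its mollifications. The functions $f_n=(\theta-\theta_n)Tu$, extended by zero outside $Q$, tend to $0$ in $L^2$ by dominated convergence. Let $v_n$ be given by Lemma \ref{lem:L2}, with data $\theta_n$ and $f_n$. Then $u_n=u-v_n$ converges to $u$ in $W(Q)$. It solves $\partial_tu_n=L_{\theta_n}u_n$, and so it is smooth in $Q$.

Inequality \eqref{eq:kato} is stable under this convergence, so we may assume that $u$ and $\theta$ are smooth. Let $\rho=Tu$. Applying $T$ to $\partial_tu=L_0u+\theta\rho$, and using $TL_0=L_0T$, we get
\[
\partial_t\rho=L_0\rho+T(\theta\rho)=\sum_{i,j}\partial_{ij}(a_{ij}\rho).
\]
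Let $\rho_\eps=(\rho^2+\eps^2)^{1/2}$ and $c=\sum\partial_{ij}a_{ij}$. Since $\rho_\eps$ is a convex function of $\rho$, the chain rule gives
\[
\partial_t\rho_\eps\leq\sum_{i,j}\partial_{ij}(a_{ij}\rho_\eps)-c\,\frac{\eps^2}{\rho_\eps},
\]
as in Kato's inequality \cite{kato}. The last term is bounded by $|c|\eps$. We test with $\varphi$ and let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:mono}]
By \eqref{eq:bellman},
\[
\partial_t\psi+L_\theta\psi=L_\theta\psi-\max\{L_0\psi,L_1\psi\}\leq0 .
\]
Thus \eqref{eq:mono} follows by choosing $\varphi=\chi(t)\eta\psi$ in \eqref{eq:kato}, with $0\leq\chi\in C_c^\infty(I)$. If $\Omega=\R^N$, the decay of $\Psi$ allows us to let $\eta\to1$. For $x_0=0$, $\tau=0$ and $t=-r^2$, the integral on the left of \eqref{eq:mono} then becomes $\Phi(r)$.
\end{proof}

The local version of the formula gives a Morrey estimate.

\begin{corollary}\label{cor:morrey}
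Let $u$ solve \eqref{eq:main} in $Q_1$. For every $(x_0,t_0)\in\R^{N+1}$ and $r>0$,
\[
\int_{Q_r(x_0,t_0)\cap Q_{5/8}}|Tu|\,\de x\,\de t\leq Cr^{N+\alpha}\|u\|_{L^2(Q_1)}.
\]
\end{corollary}

\begin{proof}
If the domain of integration is not empty, it lies in a cylinder $Q_{2r}(x_1,t_1)$ with $(x_1,t_1)\in\overline{Q}_{5/8}$. Hence we may assume that $(x_0,t_0)\in\overline{Q}_{5/8}$.

Fix $\eta\geq0$ equal to $1$ in $Q_{3/4}$, and vanishing in $Q_1\setminus Q_{7/8}$. We use \eqref{eq:mono} with $I=(-1,t_0)$ and $\tau=t_0+r^2$. If $t<t_0$ and $(x,t)\notin Q_{3/4}$, then $|x-x_0|^2+\tau-t\geq1/64$. By \eqref{eq:psibound}, the bracket in \eqref{eq:mono} is therefore bounded independently of $r$, $x_0$ and $t_0$. Integrating in time and recalling \eqref{eq:cacc}, we find
\[
\int_{B_1}|Tu|\,\eta\psi\,\de x\leq C\|u\|_{L^2(Q_1)}\qquad\text{for a.e. }t\in(-1,t_0).
\]
Since $P$ is positive and continuous, $\psi\geq cr^{-\sigma}$ in $Q_r(x_0,t_0)$. We conclude by integrating over a time interval of length at most $r^2$, because $\sigma+2=N+\alpha$.
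\end{proof}

\subsection{A conservation law}

We now choose the coefficient for which $\Psi$ is an exact solution. Let $\theta^*(x,t)=1$ if $t<0$ and $T\Psi(x,-t)>0$, and $\theta^*(x,t)=0$ otherwise.

\begin{proposition}\label{prp:cons}
Equation \eqref{eq:main} with $\theta=\theta^*$ has a solution in $\R^N\times(-1,1)$ such that
\begin{equation}\label{eq:cons}
\int_{\R^N}u(x,-r^2)\,(TP)(x/r)\,\de x=r^{N+\alpha}\qquad\text{for every }r\in(0,1).
\end{equation}
If this solution belongs to $\C^\gamma(Q_{1/2})$, then $\gamma\leq\alpha$.
\end{proposition}

\begin{proof}
By Remark \ref{rem:less2} we can pick $u_0\in C_c^\infty(\R^N)$ with $\int u_0\,TP=1$. Lemma \ref{lem:L2}, with $f=L_{\theta^*}u_0$, provides a solution $u=u_0+v\in W(\R^N\times(-1,1))$ with $u(\cdot,-1)=u_0$. The function $\psi(x,t)=\Psi(x,-t)$ lies in $W(\R^N\times(-1,-\eps))$ for every $\eps\in(0,1)$, and
\[
\partial_tu=L_0u+\theta^*Tu,\qquad-\partial_t\psi=L_0\psi+\theta^*T\psi .
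\]
By density of smooth functions in $W$, the map $t\mapsto\int u\,T\psi$ is absolutely continuous on $[-1,-\eps]$, with derivative
\[
\int_{\R^N}\left(\partial_tu\,T\psi+Tu\,\partial_t\psi\right)\de x=\int_{\R^N}\left(L_0u\,T\psi-Tu\,L_0\psi\right)\de x=0 .
\]
Here the terms containing $\theta^*$ cancel, and the last equality is Plancherel's theorem. Thus $\int u\,T\psi\equiv1$, which is \eqref{eq:cons}.

Assume that $u\in\C^\gamma(Q_{1/2})$, and let $r<1/2$. As $TP$ is even and has zero mean,
\[
2r^{N+\alpha}=\int_{\R^N}\left[u(x,-r^2)-2u(0,-r^2)+u(-x,-r^2)\right](TP)(x/r)\,\de x .
\]
The ball $B_{1/2}$ contributes $O(r^{N+\gamma})$. Its complement contributes $O(e^{-c/r^2})$, because $TP$ has Gaussian decay while $\|u(\cdot,t)\|_{L^2(\R^N)}$ and $u(0,-r^2)$ are bounded. Letting $r\to0$ we obtain $\gamma\leq\alpha$.
\end{proof}

\begin{corollary}\label{cor:positive}
We have $0<\alpha<2$.
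\end{corollary}

\begin{proof}
The upper bound is Remark \ref{rem:less2}. By the local maximum principle and the H\"older estimate of Krylov and Safonov (see \cite{ks} and \cite[Chapter VII]{lie}), there are $\gamma\in(0,1)$ and $C$, independent of $\theta$, such that smooth solutions satisfy $\|u\|_{\C^\gamma(Q_{1/2})}\leq C\|u\|_{L^2(Q_1)}$. Lemma \ref{lem:kato} extends this bound to all solutions, and Proposition \ref{prp:cons} gives $\alpha\geq\gamma$.
\end{proof}

\section{Self-similar profiles}\label{sec:profiles}

In this section we compute $\sigma$ for the operators of Theorem \ref{thm:value}. The facts that we use on Kummer's functions are in \cite[Chapter 13]{nist}.

Let $E_R=\R^d\setminus\overline B_R$. The Gaussian Sobolev space embeds compactly in the Gaussian $L^2$ space. Hence, for $\omega=B_R$ and $\omega=E_R$, the infimum in \eqref{eq:gamma} corresponds to a positive radial solution of
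\begin{equation}\label{eq:OU}
\Delta\phi=\tfrac12\left(y\cdot\nabla\phi-\mu(\omega)\phi\right)\quad\text{in }\omega,\qquad\phi=0\quad\text{on }\partial\omega .
\end{equation}
In the variable $|y|^2/4$ this is Kummer's equation, with parameters $-\mu/2$ and $d/2$. In $B_R$, the function $\phi$ is a multiple of the regular solution $M$. In $E_R$ it is a multiple of $U$, since the other solutions are not square integrable with respect to the weight.

The two eigenvalues depend continuously and strictly monotonically on $R$, and $\mu(B_R)\to0$ as $R\to\infty$. Both are equal to $2$ at $R=\sqrt{2d}$, with eigenfunctions $\pm(2d-|y|^2)$. As $R\to0$, $\mu(E_R)$ decreases to $0$ if $d\geq2$, since points have zero capacity. If $d=1$ it decreases to $1$, the limiting eigenfunction being $|y|$.

It follows that \eqref{eq:balance} has a unique solution $R$, which lies between $\sqrt{2d}$ and $\sqrt{2d\Lambda}$. It also follows that $\alpha_d$ is continuous and strictly decreasing, that $\alpha_d(1^+)=2$, and that
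\begin{equation}\label{eq:sigmad}
\sigma_d:=d-2+\alpha_d(\Lambda)>0 .
\end{equation}

Let $\phi_-$ and $\phi_+$ be the positive eigenfunctions of $B_R$ and of $E_{R/\sqrt\Lambda}$. We set
\[
V(r)=\begin{cases}-\phi_-(r)&r\leq R\\ \phi_+(r/\sqrt\Lambda)&r>R,\end{cases}
\qquad
\bar a(r)=\begin{cases}1&r\leq R\\ \Lambda&r>R.\end{cases}
\]
Both one-sided derivatives of $V$ at $R$ are positive, so we can normalize $\phi_+$ to make $V$ of class $C^1$. Identifying radial functions with their profiles, we have
\begin{equation}\label{eq:V}
\bar a\,\Delta V=\tfrac12\left(rV'-\alpha_dV\right)\qquad\text{for }r\neq R .
\end{equation}
The asymptotic expansion of $U$ shows that, as $r\to\infty$,
\begin{equation}\label{eq:Vinfty}
r^{-\alpha_d}V(r)\to c_0>0,\qquad V'(r)=O(r^{\alpha_d-1}),\qquad V''(r)=O(r^{\alpha_d-2}).
\end{equation}
The profile $V$ is of the type considered in \cite{cs}. A first order transformation turns it into the profile of \cite{kpv}.

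\begin{proposition}\label{prp:sigma}
If $L_0=\Delta$ and $L_1=\Lambda\Delta_{x'}+\Delta_{x''}$, with $x'\in\R^d$, then $\alpha=\alpha_d(\Lambda)$.
\end{proposition}

\begin{proof}
Define
\[
G(r)=\exp\left(-\int_0^r\frac{\varrho}{2\bar a(\varrho)}\,\de\varrho\right),\qquad P_d=G\,(rV'-\alpha_dV).
\]
Using \eqref{eq:V} we compute
\[
P_d'=G\left[-r\Delta V+rV''+(1-\alpha_d)V'\right]=-\sigma_d\,GV',
\]
and then
\begin{equation}\label{eq:lapP}
\Delta P_d=-\sigma_dG\left[\Delta V-\frac r{2\bar a}V'\right]=\frac{\sigma_d\alpha_d}{2\bar a}\,GV .
\end{equation}
Since $V(R)=0$, we see that $P_d\in C^2(\R^d)$. By \eqref{eq:sigmad}, $\Delta P_d$ is negative for $r<R$ and positive for $r>R$. Therefore
\begin{equation}\label{eq:Pd}
\max\{\Delta P_d,\Lambda\Delta P_d\}=\bar a\,\Delta P_d=-\tfrac12\left(rP_d'+\sigma_dP_d\right).
\end{equation}
By \eqref{eq:Vinfty}, $P_d$ and $P_d'$ have Gaussian decay. The function $r^{d-1}P_d'$ vanishes at $0$ and at infinity, and by \eqref{eq:lapP} it first decreases and then increases. Thus $P_d'<0$, and consequently $P_d>0$.

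Now \eqref{eq:Pd} shows that
\[
s^{-\sigma_d/2}P_d\left(|x'|/\sqrt s\right)\cdot s^{-(N-d)/2}e^{-|x''|^2/(4s)}
\]
solves \eqref{eq:bellman}, because the second factor is a positive solution of the heat equation in $x''$. This function has the form \eqref{eq:selfsim}. By uniqueness $\sigma=\sigma_d+N-d$, which is the claim.
\end{proof}

\begin{remark}\label{rem:extremal}
Let $d=N$ and $\alpha=\alpha_N(\Lambda)$, and put
\[
u^*(x,t)=(-t)^{\alpha/2}V\left(|x|/\sqrt{-t}\right),\qquad t<0 .
\]
By \eqref{eq:Vinfty} we have $u^*(x,0^-)=c_0|x|^\alpha$ and $|D^2u^*|\leq C(|x|^2-t)^{\alpha/2-1}$. This bound is square integrable in $Q_1$, since $\alpha>0$, and $\alpha>1$ if $N=1$. By \eqref{eq:V}, $u^*$ is then a solution of \eqref{eq:scalar}, with $a=1$ where $u^*<0$ and $a=\Lambda$ where $u^*>0$. So the worst singularity is created by a ball of slow material which shrinks to a point inside the fast one.
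\end{remark}

\begin{lemma}\label{lem:asympt}
The asymptotic formulae of Theorem \ref{thm:value} hold.
\end{lemma}

\begin{proof}
Let $\nu=\alpha_d/2$, $b=d/2$, $z=R^2/4$ and $\zeta=z/\Lambda<b$, so that
\[
M(-\nu,b,z)=U(-\nu,b,\zeta)=0 .
\]
If $\nu$ has a positive limit as $\Lambda\to\infty$, then $R$ stays bounded and $R/\sqrt\Lambda\to0$. In view of \eqref{eq:balance}, this shows that $\nu\to0$ for $d\geq2$. For $d=1$ it shows that $\nu\to1/2$, $z\to z_*$ and $\zeta\to0$.

If $d=1$, the formula expressing $U$ in terms of $M$ gives
\[
\frac{M(-\nu,1/2,\zeta)}{\Gamma(1/2-\nu)}=\frac{2\sqrt\zeta\,M(1/2-\nu,3/2,\zeta)}{\Gamma(-\nu)} .
\]
As $\Gamma(-1/2)=-2\sqrt\pi$, we deduce $\nu-1/2\sim\sqrt{\zeta/\pi}$, as claimed.

Let $d\geq2$. The power series of $M$ gives
\[
\frac1\nu=\sum_{j\geq1}\frac{(1-\nu)_{j-1}}{(b)_j}\,\frac{z^j}{j!}.
\]
For $\nu\leq1/2$ the coefficient of $z^j/j!$ lies between $cj^{-b-1/2}$ and $Cj^{-b}$. Hence $z\to\infty$ and
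\begin{equation}\label{eq:z}
z\sim\log(1/\nu).
\end{equation}
Next, the integral representation of $U$, continued analytically to $0<\nu<1$, reads
\[
\Gamma(-\nu)U(-\nu,b,\zeta)=\int_0^\infty\left[e^{-\zeta t}(1+t)^{b+\nu-1}-1\right]t^{-\nu-1}\,\de t .
\]
The integral over $(0,1)$ stays bounded, and $1\leq(1+1/t)^\nu\leq2^\nu$ for $t\geq1$. Thus
\[
\frac1\nu\sim\int_1^\infty e^{-\zeta t}(1+t)^{b-1}\,\frac{\de t}t .
\]
This forces $\zeta\to0$. It then gives $1/\nu\sim\log(\Lambda/z)$ if $b=1$, and $1/\nu\sim\Gamma(b-1)(\Lambda/z)^{b-1}$ if $b>1$. Together with \eqref{eq:z}, we obtain $1/\nu\sim\log\Lambda$ in the first case and $z\sim(b-1)\log\Lambda$ in the second. The lemma follows.
\end{proof}

\section{Optimal $\C^\alpha$ bounds}

We can now prove the results stated in the introduction. It remains to convert the Morrey estimate into a H\"older estimate, which involves only an operator with constant coefficients.

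\begin{proof}[Proof of Theorem \ref{thm:main}]
Corollary \ref{cor:positive} and Proposition \ref{prp:cons} give the first and the last assertion. To prove the estimate, assume $\|u\|_{L^2(Q_1)}=1$. Let $g=\theta\,Tu$ in $Q_{5/8}$ and $g=0$ elsewhere. Then $\partial_tu-L_0u=g$ in $Q_{5/8}$ and, by Corollary \ref{cor:morrey},
\begin{equation}\label{eq:g}
\int_{Q_r(x,t)}|g|\leq Cr^{N+\alpha}\qquad\text{for all }(x,t)\in\R^{N+1},\ r>0 .
\end{equation}

Let $H$ be the fundamental solution of $\partial_t-L_0$. Fix $\chi\in C_c^\infty(1/4,4)$ such that $\sum_{k\geq0}\chi(4^kt)=1$ for $0<t<1$, and set
\[
H_k(x,t)=\chi(4^kt)H(x,t),\qquad v_k=H_k*g,
\]
the convolution being in space and time. The kernel $H_k$ is smooth, it is supported in $\{0<t<4^{1-k}\}$, and
\[
|\partial_t^iD^jH_k(x,t)|\leq C_{ij}\,2^{k(N+2i+j)}e^{-c4^k|x|^2}.
\]
We cover the slab $\R^N\times(t-4^{1-k},t)$ with a lattice of cylinders of radius $2^{1-k}$, use \eqref{eq:g} on each of them, and sum the Gaussian factors. The result is
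\begin{equation}\label{eq:vk}
\|\partial_t^iD^jv_k\|_{L^\infty}\leq C_{ij}\,2^{k(2i+j-\alpha)}.
\end{equation}
Since $\alpha>0$, the series $v=\sum_{k\geq0}v_k$ converges uniformly. Since $\alpha<2$, \eqref{eq:vk} also gives
\begin{align*}
|v(x+h,t)-2v(x,t)+v(x-h,t)|&\leq C\sum_k2^{-k\alpha}\min\{1,4^k|h|^2\}\leq C|h|^\alpha,\\
|v(x,t)-v(x,t')|&\leq C\sum_k2^{-k\alpha}\min\{1,4^k|t-t'|\}\leq C|t-t'|^{\alpha/2}.
\end{align*}
The same summation, with first differences, bounds the usual parabolic H\"older norm of exponent $\alpha$ of $v$ if $\alpha<1$, and that of exponent $\alpha-1$ of $\nabla v$ if $\alpha>1$.

For $t<0$ we have $v=H*g$. Thus $u-v$ solves $\partial_t(u-v)=L_0(u-v)$ in $Q_{5/8}$, where its $L^2$ norm is bounded. All its derivatives are then bounded in $Q_{1/2}$, and $u$ satisfies the same estimates as $v$ there.
\end{proof}

Theorem \ref{thm:value} now follows from Theorem \ref{thm:main} and the results of Section \ref{sec:profiles}. In the remaining proofs we use the fact that, by scaling and covering, the pair $Q_{1/2}\subset Q_1$ in Theorem \ref{thm:main} can be replaced by any pair $Q_r\subset Q_{r'}$ with $r<r'$.

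\begin{proof}[Proof of Corollary \ref{cor:nash}]
The equation says that the form $v\,\de x+a\,\partial_xv\,\de t$ is closed in the rectangle $Q_1$. Let $u$ be its primitive with zero mean on $Q_{3/4}$. Then $u\in W(Q_1)$ and $\partial_tu=a\,\partial_{xx}u$. Poincar\'e's inequality and the energy inequality for $v$ give
\[
\|u\|_{L^2(Q_{3/4})}\leq C\|v\|_{L^2(Q_1)}.
\]
Since $\alpha_1(\Lambda)>1$, the estimate for $v=\partial_xu$ follows from the gradient bound just proved. On the other hand, by Remark \ref{rem:extremal} the function $\partial_xu^*$ is a weak solution, and its trace at $t=0$ is a nonzero multiple of $|x|^{\alpha_1-2}x$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:barenblatt}]
Write $\alpha=\alpha_N(\Lambda)$. For small $h>0$, the quotient $(w(x,t)-w(x,t-h))/h$ solves in $Q_{7/8}$ an equation of the form \eqref{eq:scalar}. Its $L^2$ norm is at most $\|\partial_tw\|_{L^2(Q_1)}$. Letting $h\to0$ in the estimate, we get $\partial_tw\in\C^\alpha(Q_{3/4})$. If $\alpha<1$, then
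\[
\partial_tw-\Delta w=\partial_tw-F^{-1}(\partial_tw)\in\C^\alpha(Q_{3/4}),
\]
and Schauder's estimates give $D^2w\in\C^\alpha(Q_{1/2})$.

Now let $F(p)=\max\{p,\Lambda p\}$. According to Remark \ref{rem:extremal}, $\Delta u^*=\partial_tF^{-1}(u^*)$. Define
\[
w^*(x,t)=\frac{c_0|x|^{2+\alpha}}{\Lambda(2+\alpha)(N+\alpha)}-\int_t^0u^*(x,t')\,\de t' .
\]
The Laplacian of the first term is $F^{-1}(u^*(x,0^-))$. Hence $\Delta w^*=F^{-1}(u^*)$ and $\partial_tw^*=u^*$, so that $w^*\in W(Q_1)$ solves the equation. At $t=0$, both $\partial_tw^*$ and $\Delta w^*$ are positive multiples of $|x|^\alpha$.
\end{proof}

We close with the Liouville type theorem which corresponds to our estimate.

\begin{proposition}
Let $u$ solve \eqref{eq:main} in $Q_r$ for every $r>0$, and assume that $\sup_{Q_r}|u|=o(r^\alpha)$ as $r\to\infty$. Then $u$ is affine in $x$ and independent of $t$.
\end{proposition}

\begin{proof}
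By scaling Theorem \ref{thm:main}, the two difference quotients in the norm of $\C^\alpha(Q_{r/2})$ are bounded by $Cr^{-\alpha}\sup_{Q_r}|u|$. This tends to zero, so the second differences of $u$ in space and its differences in time all vanish.
\end{proof}

For equation \eqref{eq:scalar}, the function $u^*$ shows that $o(r^\alpha)$ cannot be replaced by $O(r^\alpha)$.

\end{document}
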